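# The Ladyzhenskaya–Lions uniqueness exponent for power-law fluids is sharp

Claude

*Autonomous unpublished manuscript*

**Abstract.** Finite-energy solutions of the incompressible power-law system, with forces in the natural dual space, have been known since the 1960s to be unique when $p\ge 1+d/2$. We prove that uniqueness fails for every $p\in(\frac{2d}{d+2},1+\frac d2)$ and every $d\ge2$. In three dimensions this includes the range $11/5\le p<5/2$, where the equation is energy-critical or subcritical and all weak solutions satisfy the energy equality. For pure power laws in dimension $d\ge3$, including the Smagorinsky model without molecular viscosity, uniqueness fails however large $p$ is. We also show that the exponent $1+d/2$ in the pathwise uniqueness theorem of Terasawa and Yoshida is sharp once an adapted force is allowed.

## 1. Introduction

Let $\Omega$ be the torus $\mathbb T^d$ or a bounded smooth domain in $\mathbb R^d$ with the no-slip condition, $d\ge2$. We consider

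$$\mathcal N(u):=\partial_tu+\operatorname{div}(u\otimes u)-\operatorname{div}S(Du)=f-\nabla\pi,\qquad \operatorname{div}u=0.\tag{1}$$

Here $Du$ is the symmetric gradient and

$$S(D)=\nu(\kappa^r+|D|^r)^{(p-2)/r}D,\qquad \nu,r>0,\quad\kappa\ge0,\quad p>1.$$

The choice $r=2$, $\kappa=1$ is the law of [TY]. The choice $r=p-2$ is Ladyzhenskaya's law, and $\kappa=0$ is the pure power law.

Let $H$ and $V_p$ be the closures in $L^2$ and $W^{1,p}$ of the smooth solenoidal fields with compact support (with mean zero, on the torus). For $f\in L^{p'}(0,T;V_p')$, a *weak solution* is a field $u\in C_w([0,T];H)\cap L^p(0,T;V_p)$ satisfying (1) against solenoidal test fields. It is a *Leray–Hopf solution* if, for all $t$,

$$\tfrac12\|u(t)\|_2^2+\int_0^t\!\!\int_\Omega S(Du):Du\le\tfrac12\|u(0)\|_2^2+\int_0^t\langle f,u\rangle.\tag{2}$$

If $p\ge p_c:=\frac{3d+2}{d+2}$, every weak solution satisfies (2) with equality. The exponent $p_c$ is also energy-critical for the scaling of the pure power law.

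### Previous results

*Existence* holds for $p>\frac{2d}{d+2}$, by Diening, Růžička and Wolf [DRW].

*Uniqueness* for all data holds when $\kappa>0$ and $p\ge1+d/2$, by Ladyzhenskaya and Lions [La, Li, MNRR]. Terasawa and Yoshida [TY] extended this to additive noise. For $d=3$, $\kappa>0$ and $p\ge 11/5$, uniqueness is known for better data:

- Bulíček, Kaplický and Pražák [BKP] assume $u(0)\in V_p$ and fractional time regularity of $f$. They record that uniqueness in the natural class is open.
- Lü and Zhu [LZ] treat the unforced stochastic equation with $H^1$ data and noise.

*Non-uniqueness* of Leray–Hopf solutions is known for $p<\frac{2d}{d+2}$, by Burczak, Modena and Székelyhidi [BMS]. For $p=2$, $d=3$ it is due to Albritton, Brué and Colombo [ABC]; see [HWY, HQSZ, CIJP] for recent work removing the force in that case. For $p<p_c$, non-unique distributional solutions, with regularity below the energy class, were constructed in [BMS, LZ]. To our knowledge, no non-uniqueness in the energy class was known for any $p>2$, and none of any kind for $p\ge p_c$, $p\neq2$.

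### New results

**Theorem 1.** *Let $d\ge2$ and $p>\frac{2d}{d+2}$. Assume either*

1. *$p<1+d/2$, or*
2. *$\kappa=0$ and $d\ge3$.*

*Then there are $T>0$, a force $f\in L^{p'}(0,T;V_p')$, and two Leray–Hopf solutions $u,v$ of (1) with $u(0)=v(0)=0$ that differ on every interval $(0,t)$. The solution $u$ is smooth for $t>0$ and satisfies the energy equality. If $\kappa>0$ and $r=2$, then $f$ is also smooth for $t>0$.*

**Corollary.** *Let $\kappa>0$, $d\ge2$ and $p>\frac{2d}{d+2}$. Leray–Hopf solutions are unique for all $T$, all $u(0)\in H$ and all $f\in L^{p'}(0,T;V_p')$ if and only if $p\ge1+d/2$.*

Thus the threshold in three dimensions is $5/2$, although scaling suggests $11/5$.

**Theorem 2.** *Let $\Omega=\mathbb T^d$, $\kappa>0$ and $2\le p<1+d/2$. Let $W$ be any Brownian motion in $H$ that takes values in every Sobolev space. There are $T>0$ and a $W$-adapted force $f$, with all moments finite in $L^{p'}(0,T;V_p')$, such that*

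$$du+\operatorname{div}\big(u\otimes u-S(Du)\big)\,dt+\nabla d\pi=f\,dt+dW,\qquad u(0)=0,$$

*has two adapted solutions $u,v$ on an extension of the probability space. Both have all moments finite in $L^\infty(0,T;H)\cap L^p(0,T;V_p)$. Almost surely they differ on every interval $(0,t)$. The laws of $(W,u)$ and $(W,v)$ are different.*

A force cancels in the uniqueness proof of [TY], so that proof still applies for $p\ge1+d/2$. Theorem 2 shows that this range is optimal.

By [BKP, LZ], the force cannot be omitted from either theorem when $d=3$, $\kappa>0$ and $p\ge11/5$. We do not treat the unforced problem with rough initial data, or the case $\kappa=0$, $d=2$, $p>2$.

### Idea of the proof

Write $a\odot b=\frac12(a\otimes b+b\otimes a)$ and

$$\Phi(E,G)=\tfrac12\big(S(E+G)-S(E-G)\big).$$

As in Golovkin's trick (see [DM]), we look for solutions of the form $U\pm w$. We have

$$\tfrac12\big(\mathcal N(U+w)-\mathcal N(U-w)\big)=\partial_tw+\operatorname{div}(2U\odot w)-\operatorname{div}\Phi(DU,Dw).\tag{3}$$

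An unstable vortex $U$ with radius $\sqrt t$ and strain $1/t$ has finite dissipation exactly when $p<1+d/2$. For $p>2$ one expects it to be stabilized by its large viscosity $t^{2-p}$. However, a small difference $w$ feels that viscosity only where $DU\neq0$.

The main new observation is that, for $d\ge3$, fine oscillations can give $DU$ and $Dw$ essentially disjoint supports while increasing their sizes by only a bounded factor. The difference $w$ then feels a bounded effective viscosity, which we can prescribe exactly.

### Results used without proof

We use standard linear theory and the following three facts.

**(F1) An unstable vortex** (Vishik [V]; in this form [ABC, §2.2, Proposition 2.2 and its proof]). There are a smooth compactly supported field $U_0=\zeta(|x|)x^\perp$ on $\mathbb R^2$ and an integer $m\ge2$ with the following properties. On the space of $L^2$ functions $g(|x|)e^{im\vartheta}$, the operator $K_0\omega=(\nabla^\perp\Delta^{-1}\omega)\cdot\nabla\operatorname{curl}U_0$ is compact, and $-U_0\cdot\nabla-K_0$ has an eigenvalue with positive real part.

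**(F2) Classical well-posedness** [La, Li, MNRR]. Let $q\ge\max(p,1+d/2)$, $\delta>0$ and $J(D)=(1+|D|^2)^{(q-2)/2}D$. With stress $S+\delta J$, datum in $H$ and force in $L^{q'}(V_q')$, equation (1) has a unique solution in $C(H)\cap L^q(V_q)$. Its time derivative lies in $L^{q'}(V_q')$. The same Galerkin argument works pathwise for $u-W$ when a spatially smooth noise is added, and gives an adapted solution.

**(F3) Compactness** (the Lipschitz truncation step in [DRW]; see also [BDS, §3]). Let $p>\frac{2d}{d+2}$. Suppose $v_n$ is bounded in $L^\infty(H)\cap L^p(V_p)$ and $v_n\to v$ in $L^2_{t,x}$. Suppose also that $\mathcal N(v_n)=g+\operatorname{div}R_n$ against solenoidal test fields, where $g$ is a fixed distribution and $R_n\to0$ in $L^s_{t,x}$ for some $s>1$. Then $Dv_n\to Dv$ in measure, and $\mathcal N(v)=g$.

The proof of (F3) uses only the equation for $v_n-v$, in which $g$ cancels. For $p\ge p_c$, our use of (F3) can be replaced by Minty's argument.

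## 2. Prescribing the effective viscosity

Let $\mathbb S$ be the space of trace-free symmetric $d\times d$ matrices. A *shear* is a matrix $a\odot\xi$ with $a\perp\xi$, or equivalently an element of $\mathbb S$ of rank at most two. For $\xi\ne0$, put $\mathbb W_\xi=\{a\odot\xi:a\perp\xi\}$. We use the laminate framework of Tartar and Müller–Šverák (see [MS]).

### 2.1 Separating two strains

A *tree* is a finite binary tree with a unit vector $\xi$ attached to each internal node. A *strain* on a tree assigns a matrix in $\mathbb S$ to each node. We require that a node with value $X$ and vector $\xi$ have children with values $X\pm N$, for some $N\in\mathbb W_\xi$. Leaves are indexed by $i$ and have weights $\theta_i=2^{-\operatorname{depth}(i)}$.

**Lemma 3.** *Let $d\ge3$ and $E,G\in\mathbb S$. There is a tree of depth at most $C(d)$ carrying strains with roots $E$ and $G$ such that, at every leaf,*

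$$|E_i|\le C(d)|E|,\qquad |G_i|\le C(d)|G|,\qquad E_i=0\ \text{ or }\ G_i=0.$$

*Proof.* If $E$ and $G$ lie in the same space $\mathbb W_\xi$, one split gives $(2E,0)$ and $(0,2G)$. We reduce to this case by splitting one matrix at a time, leaving the other unchanged. We repeatedly use that $X_1+X_2$ splits into $2X_1$ and $2X_2$ when $X_1,X_2\in\mathbb W_\xi$. There are boundedly many steps, and each increases norms by a bounded factor.

*Step 1: reduction to shears.* If $X$ has rank at least three, it has two nonzero eigenvalues $\lambda,\lambda'$ of the same sign, with orthonormal eigenvectors $e,e'$. The matrices $X\pm2\sqrt{\lambda\lambda'}\,e\odot e'$ have smaller rank, and their ranges lie in that of $X$. Iterating, we split $X$ into shears.

*Step 2: both ranges lie in one three-dimensional space.* By Step 1 we may take $G$ to be a multiple of $e_1\odot e_2$, where $e_1,e_2,e_3$ is an orthonormal basis of that space. Split $E$ by the shear

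$$N=\big(E_{11}e_1-E_{22}e_2+(E_{22}-E_{11})e_3\big)\odot(e_1+e_2+e_3).$$

Then $(E-N)_{11}=0$ and $(E+N)_{22}=0$. So we may assume $n\cdot En=0$ and $G\in\mathbb W_n$ for a unit vector $n$.

The block of $E$ orthogonal to $n$ is now trace-free. Hence, in a suitable orthonormal basis $n,g,h$,

$$E=x\,n\odot g+y\,n\odot h+z\,g\odot h.$$

Splitting by $n\odot(xg-yh)$ gives $g\odot(2xn+zh)$ and $h\odot(2yn+zg)$. These split, within $\mathbb W_g$ and $\mathbb W_h$ respectively, into multiples of $n\odot g$, $n\odot h$ and $g\odot h$.

The first two lie in $\mathbb W_n$, as does $G$. For the third, split $G$ within $\mathbb W_n$ into multiples of $n\odot g$ and $n\odot h$. The resulting pairs lie in $\mathbb W_g$ and $\mathbb W_h$ respectively.

*Step 3: shears in orthogonal planes.* Up to rotation and separate scalings, $E=e_3\otimes e_3-e_4\otimes e_4$ and $G=e_1\odot e_2$. Split $E$ by $\frac12(e_3\otimes e_3-e_1\otimes e_1)$. The children are multiples of

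$$X=e_1\otimes e_1+\lambda\,g\otimes g-(1+\lambda)\,h\otimes h,$$

with $(\lambda,g,h)=(2,e_4,e_3)$ or $(1,e_3,e_4)$. Next split $G$ into $G'=(e_1\pm2h)\odot e_2$, and put $b=2e_1\mp h$. Then $G'b=G'g=0$ and $b\cdot Xb=3-\lambda>0$.

Let $s=\sqrt{(3-\lambda)/\lambda}$. Since $Xb\perp g$, we may split $X$ into $X+2\epsilon s^{-1}g\odot Xb$, $\epsilon=\pm1$. Direct multiplication shows that this matrix annihilates $b-\epsilon sg$, and so does $G'$. Step 2 therefore applies in the orthogonal complement of this vector within $\operatorname{span}(e_1,\dots,e_4)$.

*Step 4: the general case.* By Step 1, let $G$ be a shear with range in a plane $\Pi$, and let $E=a\odot b$ with $a\perp b$. Write $a=a'+a''$, where $a'$ is the orthogonal projection of $a$ onto $\Pi+\mathbb Rb$. Write $b=b'+b''$, where $b'$ is the projection of $b$ onto $\Pi$.

Splitting within $\mathbb W_b$ and then within $\mathbb W_{a''}$ reduces $E$ to multiples of $a'\odot b$, $a''\odot b'$ and $a''\odot b''$. Step 2 handles the first two, and Step 3 handles the last. ∎

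### 2.2 Adding the stress

Define the following subsets of $\mathbb S^3$:

$$\mathcal K_A=\{(E,G,\Phi(E,G)):|E|,|G|\le A\},$$

$$\Lambda=\{(a\odot\xi,\ b\odot\xi,\ \Theta):\ |\xi|=1,\ \ a,b\perp\xi,\ \ \Theta\xi\in\mathbb R\xi\}.$$

Let $\mathcal K_A^{lc}$ be the smallest set that contains $\mathcal K_A$ and contains the segment between any two of its points whose difference lies in $\Lambda$. Every symmetric matrix has an eigenvector, so $(0,0,\Theta)\in\Lambda$ for all $\Theta\in\mathbb S$. Consequently

$$\mathcal C_A(E,G):=\{\Sigma:(E,G,\Sigma)\in\mathcal K_A^{lc}\}\quad\text{is convex.}\tag{4}$$

Write $S=\nabla F$, where $F$ is convex and even and $F(0)=0$. Put

$$\Psi(E,G)=\tfrac12\big(F(E+G)+F(E-G)\big)-F(E).$$

This function is convex in $G$, with gradient $\Phi$, and

$$\Psi(E,0)=0,\qquad\Psi(0,G)=F(G),\qquad\Psi(E,G)\ge\max\{0,F(G)-F(E)\}.\tag{5}$$

**Lemma 4.** *Fix a tree, a strain $(E_i)$ on it with root $E$, and $G\in\mathbb S$. Let $(G_i)$ minimize $\sum\theta_i\Psi(E_i,G_i)$ among strains with root $G$. Put $\Sigma=\sum\theta_i\Phi(E_i,G_i)$. Then $\Sigma\in\mathcal C_A(E,G)$ whenever all $|E_i|,|G_i|\le A$. Moreover, every strain $(G_i^*)$ on the tree, with root $G^*$, satisfies*

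$$\Sigma:(G^*-G)\le\sum\theta_i\Psi(E_i,G_i^*).\tag{6}$$

*Proof.* A minimizer exists by (5). Assign the stress $\Sigma_i=\Phi(E_i,G_i)$ to each leaf, and to each internal node the average of the stresses of its children.

Fix a node with vector $\xi$, and let $N\in\mathbb W_\xi$. Adding $N$ throughout one child's subtree and $-N$ throughout the other's is an admissible variation. Hence the difference $\Theta$ of the children's stresses is orthogonal to $\mathbb W_\xi$, that is, $\Theta\xi\in\mathbb R\xi$. Every split of the triples thus has its direction in $\Lambda$, which proves the first claim.

The same orthogonality gives, by induction up the tree, $\sum\theta_i\Sigma_i:X_i=\Sigma:X$ for every strain with root $X$. Apply this to $X_i=G_i^*-G_i$ and use

$$\Sigma_i:(G_i^*-G_i)\le\Psi(E_i,G_i^*)-\Psi(E_i,G_i)\le\Psi(E_i,G_i^*).\qquad∎$$

**Proposition 5.** *There are $c,C>0$, depending only on $d,p,r$, with the following property. Let $\rho>0$ and $E,G\in\mathbb S$. Suppose either*

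- *$p>2$, $d\ge3$ and $\kappa+|G|\le c\rho$, or*
- *$p<2$ and $\kappa+|E|+|G|\le c\rho$.*

*Then $(E,G,\nu\rho^{p-2}G)$ lies in the closure of $\mathcal K_A^{lc}$, with $A=C(\rho+|E|)$.*

The essential point is that for $p>2$ there is no restriction on $E$.

*Proof.* By homogeneity in $(\kappa,E,G)$ we may take $\rho=\nu=1$. We may also take $G\neq0$ and $c\le1$. By (4) and the separation theorem, it suffices to find, for each unit $B\in\mathbb S$,

$$\Sigma\in\mathcal C_A(E,G)\quad\text{with}\quad\Sigma:B\le G:B.\tag{7}$$

*Step 1: simple laminates.* Let $N\in\mathbb W_\xi$ be a unit shear and let $R>0$. Put $L_NX=X+(p-2)(N:X)N$. This operator is positive definite, uniformly in $N$.

Apply Lemma 4 to the single split $E\pm RN$, so that $G_i=G\pm Y$ with $Y\in\mathbb W_\xi$. Let $o(1)$ denote quantities that tend to zero with $\delta=(\kappa+|E|+|G|)/R$, uniformly in the other variables. Since $\Phi(E',G')=\frac12\int_{-1}^1S'(E'+sG')G'\,ds$,

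$$\Phi(E\pm RN,G')=R^{p-2}\big(L_NG'+o(1)|G'|\big)\qquad\text{for }|G'|\le2|G|.$$

On the sphere $|Y|=|G|$, the derivative of the minimized function in the direction $Y$ is therefore $R^{p-2}(L_NY:Y+o(1)|G|^2)$. This is positive for small $\delta$. By convexity the minimizer has $|Y|\le|G|$, and so

$$\Sigma=R^{p-2}\big(L_NG+o(1)|G|\big).\tag{8}$$

*Step 2: choosing $N$.* We claim that there is $\eta>0$ such that, for unit $\hat G,B\in\mathbb S$,

$$\hat G:B\le\eta\quad\Longrightarrow\quad\min_N\,(L_N\hat G):B\le-\eta.\tag{9}$$

The unit shears form one $SO(d)$-orbit, and $\mathbb S$ is an irreducible representation. So the average of $(L_N\hat G):B$ over the orbit is

$$\Big(1+\frac{p-2}{\dim\mathbb S}\Big)\,\hat G:B,$$

and the prefactor is positive. The minimum is thus negative if $\hat G:B<0$.

If $\hat G:B=0$, the function equals $(p-2)(N:\hat G)(N:B)$. It has mean zero. It is not identically zero, being a product of nonzero analytic functions on a connected manifold. Again the minimum is negative. Compactness now gives (9).

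*Step 3: proof of (7).* Put $\hat G=G/|G|$.

Suppose first that $\hat G:B\le\eta$. Take $N$ from (9), and choose $R$ so that $R^{p-2}\eta\ge2$ and $\delta$ is small. For $p>2$, a large multiple of $1+|E|$ will do. For $p<2$, take $R$ to be a small constant and then take $c$ small. By (8), $\Sigma:B\le-|G|\le G:B$.

Suppose now that $\hat G:B>\eta$. It suffices to achieve $\Sigma:B\le\eta|G|$. For $p<2$, this follows from (8) with $R$ a large constant.

For $p>2$, apply Lemma 3 to the pair $(E,G^*)$, where $G^*=G+|G|B$. Then apply Lemma 4 to the resulting tree and strain $(E_i)$, with root $G$. At each leaf $E_i=0$ or $G_i^*=0$, so (5) and (6) give

$$|G|\,\Sigma:B\le\max_iF(G_i^*)\le C(\kappa+|G|)^{p-2}|G|^2\le\eta|G|^2$$

for small $c$.

It remains to bound the leaves $G_i$ of the minimizer. Comparison with the constant strain gives $\sum\theta_i\Psi(E_i,G_i)\le C(1+|E|)^p$. The weights are bounded below because the depth is bounded. Hence (5) gives $|G_i|\le C(1+|E|)$. ∎

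### 2.3 From laminates to vector fields

**Lemma 6.** *Let $Z$ lie in the closure of $\mathcal K_A^{lc}$, let $Q$ be a cube, and let $\varepsilon>0$. There are solenoidal fields $\varphi,\psi\in C_c^\infty(Q)$ and $\tau\in C_c^\infty(Q;\mathbb S)$, with $\operatorname{div}\tau$ a gradient, such that $Z+(D\varphi,D\psi,\tau)$ lies*

- *within $\varepsilon$ of the convex hull of $\mathcal K_A$ everywhere, and*
- *within $\varepsilon$ of $\mathcal K_A$ outside a set of measure $\varepsilon|Q|$.*

*Proof.* The set of $Z$ having this property for all $Q$ and $\varepsilon$ is closed and contains $\mathcal K_A$. It lies in the convex hull of $\mathcal K_A$ if we restrict attention, as we may, to points of that hull. So it suffices to show that it contains $Z=\theta Z_1+(1-\theta)Z_2$, $0<\theta<1$, whenever it contains $Z_1,Z_2$ and $Z_1-Z_2=(a\odot\xi,b\odot\xi,\Theta)\in\Lambda$.

Put $\Theta'=\Theta-(\xi\cdot\Theta\xi)I$, so that $\Theta'\xi=0$. For $h\in C_c^\infty(Q)$, let

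$$\varphi=(\xi\cdot\nabla h)a-(a\cdot\nabla h)\xi,\qquad\psi=(\xi\cdot\nabla h)b-(b\cdot\nabla h)\xi.$$

Let $\tau$ be the trace-free part of the symmetric, divergence-free matrix field

$$\Theta'\Delta h-\Theta'\nabla^2h-(\nabla^2h)\Theta'+(\Theta':\nabla^2h)I.$$

Take $h=\lambda^{-2}\chi(x)g(\lambda\xi\cdot x)$. Here $0\le\chi\le1$ is a cutoff equal to $1$ on most of $Q$. The function $g$ is smooth and periodic, and $g''$ takes values in $[-\theta,1-\theta]$, equalling an endpoint except on short intervals. Then

$$(D\varphi,D\psi,\tau)=\chi\,g''(\lambda\xi\cdot x)(Z_1-Z_2)+O(\lambda^{-1}),$$

with no error in the interior of $\{\chi=1\}$.

For large $\lambda$, the perturbed triple stays near the segment $[Z_1,Z_2]$. It equals $Z_1$ or $Z_2$ on an open set of almost full measure. Fill most of that set with finitely many cubes, and insert in them the perturbations belonging to $Z_1$ or $Z_2$. ∎

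## 3. A linear solution growing from zero

This section concerns the linear equation

$$\partial_sw+\operatorname{div}(2U\odot w)+\nabla\pi=\operatorname{div}(\mu Dw),\qquad\operatorname{div}w=0.\tag{10}$$

We assume $0\in\Omega$.

**Proposition 7.** *Let $d\ge2$ and $a_0>0$. There are a solenoidal $\bar U\in C_c^\infty(\mathbb R^d)$, $\sigma>0$ and $a>a_0$ with the following property. Put*

$$\ell(s)=\sqrt{\sigma s},\qquad U_\sigma(s,x)=\ell(s)^{-1}\bar U\big(x/\ell(s)\big).$$

*Let $\mu\ge1$ be smooth on $\bar\Omega$ for small $s>0$. Suppose $\mu=1$ for $|x|\le R(s)$, where $R(s)/\sqrt s\to\infty$ as $s\to0$. Then (10) on $\Omega$, with $U=U_\sigma$, has an $H$-valued solution on some interval $(0,s_0]$ such that, as $s\to0$,*

$$\|w(s)\|_2=O(s^{a-1/10}),\qquad\|w(s)\|_2\neq O(s^{a+1/10}).\tag{11}$$

The strategy of bending Vishik's vortex into a ring comes from [ABC]. We give a proof covering all dimensions, both kinds of domain, and variable viscosity.

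### 3.1 Two perturbation lemmas

**Lemma 8.** *Let $\mathcal T$ be the sum of a contraction and a compact operator on a complex Hilbert space, with spectral radius $\varrho>1$. Let $1<\alpha<\varrho<\beta$, with no spectrum on the circle $|z|=\alpha$. There is $n\ge1$ such that the following holds whenever $\|\mathcal T_k-\mathcal T^n\|\le4$ for all $k\in\mathbb Z$.*

*(a) The operator $(\mathcal Ly)_k=y_{k+1}-\mathcal T_ky_k$ is invertible on the sequence space $X_\beta$ with norm $\sup_k\beta^{-nk}\|y_k\|$, with a uniform bound. Moreover, $(\mathcal L^{-1}g)_k$ depends only on the $g_j$ and $\mathcal T_j$ with $j<k$.*

*(b) There is a sequence with $\mathcal Ly=0$ and $y_0\ne0$ such that, as $k\to-\infty$, $\|y_k\|$ is $O(\alpha^{nk})$ but not $O(\beta^{nk})$.*

*In particular, every operator within distance $4$ of $\mathcal T^n$ has spectral radius at least $\alpha^n$.*

*Proof.* The spectrum of $\mathcal T$ in $|z|>1$ consists of isolated eigenvalues. Let $\Pi$ be the Riesz projection for $|z|>\alpha$.

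If all $\mathcal T_k$ equal $\mathcal T^n$, the inverse of $\mathcal L$ on $X_\beta$ is given by $\sum_{j\ge0}\mathcal T^{nj}g_{k-1-j}$. On $X_\alpha$ it is given by

$$\sum_{j\ge0}\mathcal T^{nj}(1-\Pi)g_{k-1-j}-\sum_{j\ge1}\mathcal T^{-nj}\Pi g_{k-1+j}.$$

Both inverses have norm at most $C\alpha^{-n}$, with $C$ independent of $n$. For large $n$, Neumann series give inverses $\mathcal L_\alpha^{-1}$ and $\mathcal L_\beta^{-1}$ for general $\mathcal T_k$, with bounds of the same form. This proves (a).

Let $e$ be a unit eigenvector of $\mathcal T$ with eigenvalue $\lambda$, $|\lambda|=\varrho$, and put $y_k^0=\lambda^{nk}e$. Write $\mathcal Ly^0=g^-+g^+$, with $g^-$ supported in $k\le0$ and $g^+$ in $k>0$. These have norm at most $4$ in $X_\alpha$ and $X_\beta$ respectively. Set

$$y=y^0-\mathcal L_\alpha^{-1}g^--\mathcal L_\beta^{-1}g^+.$$

Then $\mathcal Ly=0$, and $\|y_0-e\|\le C\alpha^{-n}<1$ for large $n$. Also $\|y_k\|$ is $O(\alpha^{nk})$ for $k\le0$ and $O(\beta^{nk})$ for $k\ge0$. By (a), $y\notin X_\beta$. This proves (b).

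The last assertion follows from (b) with a constant sequence $\mathcal T_k$. ∎

Fix a finite time interval. Let $P$ be the solution operator of (10) over this interval, and let $P^0$ be the one with $U=0$. The latter is a contraction.

We regard both as operators on $L^2(\mathbb R^d)$. To do so, we extend fields by zero and first apply the orthogonal projection onto the relevant solenoidal space. A torus is identified with its centred fundamental cube.

**Lemma 9.** *Let $P_j$ correspond to spaces $\Omega_j$ (domains, tori or $\mathbb R^d$), bounded viscosities $\mu_j\ge1$, and bounded drifts $U_j$. Assume that every ball is eventually contained in $\Omega_j$, with $\mu_j=1$ on it. Assume that $U_j\to U$ uniformly, with supports in a fixed ball. Let $P$ correspond to $\mathbb R^d$, $\mu=1$ and $U$.*

*Then $P-P^0$ is compact and $P_j-P_j^0\to P-P^0$ in norm. In particular, $\limsup\|P_j-P\|\le2$.*

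*Proof.* Let $g_j\rightharpoonup g$ in $L^2$, and let $w_j,w$ be the corresponding solutions. The energy estimate and Korn's identity bound $w_j$ in $L^\infty L^2\cap L^2H^1$.

Testing with compactly supported solenoidal fields, and using uniqueness for the limit problem, gives $w_j(s)\rightharpoonup w(s)$ for each $s$. Together with the $H^1$ bound, Ehrling's inequality then gives $w_j\to w$ in $L^2L^2_{\rm loc}$. Hence $U_j\odot w_j\to U\odot w$ in $L^2L^2$.

Let $z_j$ solve the Stokes problem with viscosity $\mu_j$, zero datum and force $-\operatorname{div}(2U_j\odot w_j)$. Its final value is $(P_j-P_j^0)g_j$. As above, $z_j$ converges weakly to the analogous field $z$. In the energy identity

$$\tfrac12\|(P_j-P_j^0)g_j\|_2^2+\iint\mu_j|Dz_j|^2=\iint2(U_j\odot w_j):Dz_j,$$

the right side converges to the corresponding expression for $z$. Both terms on the left are lower semicontinuous, so each converges. Thus $(P_j-P_j^0)g_j\to(P-P^0)g$ strongly.

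Applied to a constant sequence of problems, this proves compactness. Applied along arbitrary subsequences, it then proves norm convergence. ∎

### 3.2 Proof of Proposition 7

*Step 1: viscous instability in the plane.* In the space of (F1), put $R_\varepsilon(z)=(z+U_0\cdot\nabla-\varepsilon\Delta)^{-1}$ for $\operatorname{Re}z>0$. These operators have norm at most $1/\operatorname{Re}z$. They converge strongly to $R_0(z)$ as $\varepsilon\to0$, as one checks on smooth functions. Hence $R_\varepsilon K_0\to R_0K_0$ in norm, locally uniformly in $z$.

By (F1) and the analytic Fredholm theorem, there is a closed disc in $\{\operatorname{Re}z>0\}$ such that $1+R_0K_0$ is invertible on its boundary but not at its centre. For small $\varepsilon$, the operator $1+R_\varepsilon K_0$ must fail to be invertible at some point $\lambda$ of the disc. Otherwise the maximum principle would bound its inverse at the centre uniformly along a sequence $\varepsilon\to0$.

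We obtain $0\neq\omega\in H^2$ such that, with $w=\nabla^\perp\Delta^{-1}\omega$,

$$(\lambda-\varepsilon\Delta)\omega=-\operatorname{div}\big(\omega U_0+(\operatorname{curl}U_0)w\big).$$

The field in parentheses lies in $L^2$. Hence $\omega\in\dot H^{-1}$ and $w\in L^2$. It follows that $e^{\lambda s/(2\varepsilon)}w$ solves (10) with $\mu=1$ and drift $\bar U_2=U_0/(2\varepsilon)$. So the time-one operator of this drift has spectral radius greater than $1$.

*Step 2: higher dimensions.* Let $d\ge3$, and write points of $\mathbb R^d$ as $(x',x_d)$. We consider $O(d-1)$-equivariant fields $w_1\frac{x'}{|x'|}+w_2e_d$ in the coordinates $y=(|x'|-j,x_d)$, for large $j$.

Put $m_j=(1+y_1/j)^{d-2}$. Up to a constant factor, the map $w\mapsto\sqrt{m_j}\,(w_1,w_2)$ is an isometry into $L^2(\mathbb R^2)$. Incompressibility reads $\operatorname{div}_y(m_jw)=0$, and

$$|Dw|^2=|D_yw|^2+(d-2)\,w_1^2/(j+y_1)^2.$$

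Take the drift with components $\bar U_2/m_j$. It is smooth, compactly supported and solenoidal in $\mathbb R^d$.

As $j\to\infty$, we have $m_j\to1$ and $(j+y_1)^{-1}\to0$ in $C^\infty_{\rm loc}$. Every planar solenoidal test field $\phi$ is the limit of the admissible test fields $\phi/m_j$. The proof of Lemma 9 therefore applies to the equivariant problems, with the planar problem as limit. The additional term in the energy identity is nonnegative, so lower semicontinuity is unaffected.

By the last assertion of Lemma 8, for large $j$ the equivariant solution operator over a suitable time $n$ has spectral radius greater than $1$. Thus in every dimension $d\ge2$ there is a solenoidal $\bar U\in C_c^\infty(\mathbb R^d)$ whose time-one operator $\mathcal T$ has spectral radius greater than $1$.

*Step 3: self-similarity.* Fix $\alpha>1$ and $n$ from Lemma 8 for this $\mathcal T$. Let $\mathcal D_\theta g=\theta^{d/2}g(\theta\,\cdot)$, which is unitary. Put $\theta=\sqrt{1+\sigma n}$ and $\mathcal Q=\mathcal D_\theta P$, where $P$ is the whole-space operator with $\mu=1$ and drift $U_\sigma$ on $[1/\sigma,1/\sigma+n]$.

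As $\sigma\to0$, this drift tends uniformly to $\bar U$, and $\mathcal D_\theta\to1$ strongly. By Lemma 9 the compact part of $\mathcal Q$ converges in norm to that of $\mathcal T^n$. So $\|\mathcal Q-\mathcal T^n\|\le4$ for small $\sigma$, and $\mathcal Q$ has spectral radius at least $\alpha^n$.

Write this spectral radius as $\theta^{2a}$. Since $\theta\to1$ as $\sigma\to0$, we can fix $\sigma$ so that $a>a_0$.

*Step 4: the domain $\Omega$.* Apply Lemma 8 to $\mathcal Q$, with $\beta=\theta^{2a+1/5}$ and an admissible $\alpha>\theta^{2a-1/5}$. Call the resulting integer $n'$. Put $s_k=\theta^{2n'k}s_0$ and

$$\mathcal T_k=\mathcal D_{\ell(s_{k+1})}\,P_\Omega(s_{k+1},s_k)\,\mathcal D_{\ell(s_k)}^{-1}\quad(k<0),\qquad\mathcal T_k=\mathcal Q^{n'}\quad(k\ge0).\tag{12}$$

Here $P_\Omega$ is the solution operator of the problem in the proposition.

On $\mathbb R^d$ with $\mu=1$, the first expression in (12) would equal $\mathcal Q^{n'}$, by scale invariance. After rescaling by $\ell(s_k)$, both $\Omega$ and the region where $\mu=1$ exhaust $\mathbb R^d$ as $s_k\to0$. Lemma 9 thus gives $\sup_k\|\mathcal T_k-\mathcal Q^{n'}\|\le3$ for small $s_0$.

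The sequence in Lemma 8(b) defines a solution with $\mathcal D_{\ell(s_k)}w(s_k)=y_k$. Between consecutive times $s_k$, the energy estimate bounds its growth by a fixed factor. This gives (11). Finally, take the real or imaginary part. ∎

## 4. Proof of Theorem 1

### 4.1 The macroscopic flow

We work on $(0,T]$ with $T\le1$. The hypotheses split into three cases, and in each we define a function $\rho$ and an exponent $b$.

| Case | Hypothesis | $\rho(t,x)$ | $b$ |
|---|---|---|---|
| I | $2\le p<1+d/2$, with $\kappa>0$ if $p>2$ | $\rho_0$ | $0$ |
| II | $p>2$, $\kappa=0$, $d\ge3$ | $t^{2p/(p-2)}$ | $2p$ |
| III | $p<2$ | $\rho_0\big(1+(t^{-1}-1)\chi(x/\sqrt t)\big)$ | $2-p$ |

Here $0\le\chi\le1$ is smooth, equals $1$ on $B_1$, and is supported in $B_2$. The constant $\rho_0$ is chosen below. Note that Case I forces $d\ge3$. Put

$$\mu=\nu\rho^{p-2},\qquad M(t)=\mu(t,0)=\text{const}\cdot t^b,\qquad s(t)=\int_0^tM,\qquad\gamma=\frac{1+b}2.$$

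In Cases I and II, $\mu/M=1$. In Case III, $\mu/M\ge1$, with equality on $B_{\sqrt t}$, and $t/s(t)\to\infty$. So Proposition 7 applies in the time variable $s$, with viscosity $\mu/M$. With $U(t,x)=M(t)U_\sigma(s(t),x)$, it gives a solution of

$$\partial_tw+\operatorname{div}(2U\odot w)+\nabla\pi=\operatorname{div}(\mu Dw).\tag{13}$$

The field $U$ is supported in $B_{Ct^\gamma}$ and satisfies

$$|U|+t|\partial_tU|\le Ct^{\gamma-1},\qquad|\nabla U|\le\frac{(1+b)\|\nabla\bar U\|_\infty}{\sigma t}.\tag{14}$$

The last bound does not depend on $\rho_0$.

The coefficients of (13), each of their derivatives, and $1/\mu$ are bounded by powers of $1/t$. The exponents do not depend on $\sigma$ or $\rho_0$. Parabolic regularity therefore shows that $w$ is smooth for $t>0$ and

$$\|w(t)\|_{C^2}+\|\partial_tw(t)\|_{C^1}\le Ct^{-N}\sup_{t/2\le t'\le t}\|w(t')\|_2,\qquad N=N(d,p).\tag{15}$$

Indeed, energy estimates with time cutoffs bound the successive time derivatives of $w$, and stationary Stokes estimates then bound the space derivatives. Only finitely many steps are needed, and each loses a fixed power of $t$.

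We now choose the parameters in the following order.

1. Take $a_0$ so large that (11) and (15) bound the left side of (15) by $Ct$, and in Case II also by $Ct^{2p/(p-2)}$. This fixes $\bar U$ and $\sigma$.
2. Take $\rho_0$ large.
3. Take $T$ small. In Case III this ensures $\operatorname{supp}U(t)\subset B_{\sqrt t}$.
4. Multiply $w$ by a small positive constant.

By (14), these choices make $(E,G)=(DU,Dw)$ satisfy the hypothesis of Proposition 5 at every point, when $p\ne2$. By (11), there is also $L_0$ such that

$$\|w(t)\|_2\ne O(t^{L_0})\qquad(t\to0).\tag{16}$$

### 4.2 The microstructure

Let $t_k=2^{-k}T$, $I_k=[t_{k+1},t_k]$ and $\varepsilon_k=2^{-k^2}$. Put $\gamma'=\gamma$ in Cases I and II, and $\gamma'=1/2$ in Case III.

We construct smooth fields $\varphi,\psi,\tau$ on $(0,T]\times\Omega$, compactly supported in space. The fields $\varphi,\psi$ will be solenoidal, $\operatorname{div}\tau$ will be a gradient, and

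$$|DU|+|D\varphi|+|D\psi|\le C\big(1+t^{-1}\mathbf 1_{\{|x|\le Ct^{\gamma'}\}}\big),\tag{17}$$

$$\big\|\mu Dw+\tau-\Phi(DU+D\varphi,Dw+D\psi)\big\|_{L^{p'}(I_k\times\Omega)}\le\varepsilon_k,\tag{18}$$

$$|\varphi|+|\psi|+|\partial_t\varphi|+|\partial_t\psi|\le\varepsilon_k\quad\text{on }I_k\times\Omega.\tag{19}$$

For $p=2$, take all three fields to be zero.

Otherwise fix $k$. The function $\rho$ and the triple $Z=(DU,Dw,\mu Dw)$ are uniformly continuous on $I_k\times\bar\Omega$. Cover all but a small part of this set by finitely many small disjoint cells, each a time interval times a cube.

Freeze $Z$ and $\rho$ in each cell. Proposition 5 and Lemma 6 give a spatial perturbation on the cube, with $A=C(\rho+|DU|)$. Multiply it by a time cutoff that equals $1$ on most of the interval. Then

$$|D\varphi|+|D\psi|\le C(1+\rho+|DU|),$$

which gives (17).

The integrand in (18) is bounded by a constant that depends on $k$, but not on the fineness of these choices. It is arbitrarily small outside a set of arbitrarily small measure. This gives (18).

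Finally, subdivide each cube into $j^d$ equal cubes and put a rescaled copy of the perturbation in each. The distribution of the values of $(D\varphi,D\psi,\tau)$ in the cell is unchanged, so the preceding estimates persist. The fields $\varphi,\psi$ and their time derivatives are divided by $j$. Taking $j$ large gives (19).

### 4.3 The first solution and the force

Define

$$u=U+\varphi-(w+\psi),\qquad\tilde v=U+\varphi+(w+\psi),\qquad f=\mathcal N(u).$$

In all three cases,

$$\gamma'd>p-1,\qquad\gamma(d+2)>2,\qquad(1-b)p'<1+\gamma d.\tag{20}$$

In Case I, the first inequality is exactly $p<1+d/2$, and the others follow from $d\ge3$ and $p'\le2$. In Case II all three are immediate. In Case III they follow from $\gamma>1/2$, $d\ge2$ and $(1-b)p'=p<2$.

By (17), Korn's inequality and the first inequality in (20), we have $u,\tilde v\in L^p(0,T;V_p)$ and $S(Du),S(D\tilde v)\in L^{p'}_{t,x}$.

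By (14), $\|U(t)\|_2^2\le Ct^{\gamma(d+2)-2}$. The second inequality therefore gives $u(t),\tilde v(t)\to0$ in $H$ as $t\to0$.

The field $\partial_tU$ has mean zero and is supported in $B_{Ct^\gamma}$. Poincaré's inequality and (14) give

$$\|\partial_tU\|_{V_p'}+\|U\otimes U\|_{p'}\le Ct^{\,b-1+\gamma d/p'}.$$

This lies in $L^{p'}(0,T)$ by the third inequality. The fields $w,\varphi,\psi$ and their time derivatives are bounded. Hence $f$ and $\mathcal N(\tilde v)$ lie in $L^{p'}(0,T;V_p')$.

The field $u$ is smooth for $t>0$, so it satisfies the energy equality on each interval $[t',t]$ with $t'>0$. Letting $t'\to0$ shows that $u$ is a Leray–Hopf solution with zero datum, with equality in (2).

By (3) and (13), modulo gradients,

$$\begin{aligned}\tfrac12\big(\mathcal N(\tilde v)-f\big)={}&\partial_t\psi+2\operatorname{div}(U\odot\psi+\varphi\odot w+\varphi\odot\psi)\\&+\operatorname{div}\big(\mu Dw+\tau-\Phi(DU+D\varphi,Dw+D\psi)\big).\end{aligned}$$

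Therefore (14) and (17)–(19) yield

$$\|\mathcal N(\tilde v)-f\|_{L^{p'}(I_k;V_p')}\le C2^k\varepsilon_k,\qquad\|D\tilde v(t)\|_\infty\le C_*/t.\tag{21}$$

### 4.4 The second solution

Let $q=\max(p,1+d/2)$ and $S_n=S+\varepsilon_nJ$. By (F2), let $v_n$ solve (1) on $[t_n,T]$ with stress $S_n$, force $f$ and datum $\tilde v(t_n)$. Set $v_n=\tilde v$ on $[0,t_n]$.

The energy equality bounds $v_n$ in $L^\infty(H)\cap L^p(V_p)$, uniformly in $n$. It also bounds $\varepsilon_n\int_{t_n}^T\|Dv_n\|_q^q$. Hence $\varepsilon_nJ(Dv_n)\mathbf 1_{t>t_n}\to0$ in $L^{q'}_{t,x}$.

Put $e=v_n-\tilde v$ and $r_n=f-\mathcal N(\tilde v)+\varepsilon_n\operatorname{div}J(D\tilde v)$. Subtract the two equations and test with $e$. Monotonicity of $S_n$ and (21) give, on $[t_n,T]$,

$$\frac12\frac d{dt}\|e\|_2^2\le-\int D\tilde v:(e\otimes e)+\langle r_n,e\rangle\le\frac{C_*}t\|e\|_2^2+\langle r_n,e\rangle.$$

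For $k<n$, (21) gives $\|r_n\|_{L^{p'}(I_k;V_p')}\le C2^{qk}\varepsilon_k$. Also $e(t_n)=0$, and $e$ is bounded in $L^p(V_p)$. Thus, for every $L\ge C_*$,

$$t^{-2L}\|e(t)\|_2^2\le2\int_{t_n}^t(t')^{-2L}|\langle r_n,e\rangle|\,dt'\le C_L\sum_{k\ge0}2^{(2L+q)k-k^2}<\infty,\tag{22}$$

uniformly in $n$ and $t$.

By the Aubin–Lions and Arzelà–Ascoli theorems, a subsequence of $v_n$ converges to some $v$ in $L^2_{t,x}$ and in $C_w([0,T];H)$. By (F3), applied on each interval $[t_k,T]$, the limit solves (1) with force $f$. Lower semicontinuity gives (2), with $v(0)=0$.

Finally, $\tilde v-u=2(w+\psi)$. So (19) and (22) give

$$\|v(t)-u(t)-2w(t)\|_2=O(t^L)\qquad\text{for every }L.\tag{23}$$

By (16), $u$ and $v$ cannot agree on any interval $(0,t)$. ∎

## 5. Proof of Theorem 2

We are in Case I, so $\mu=M$ is constant and $s=Mt$. We repeat the construction with the noise added to the background flow, keeping every choice adapted.

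Fix a large integer $j$. Let $\mathfrak t$ be the first time at which $\|W\|_{C^{1/4}([0,t];H^j)}$ reaches $1$. Then $\mathfrak t>0$ almost surely. Put $z=W(\cdot\wedge\mathfrak t)$.

*Step 1: an adapted growing solution.* Let $\mathcal T_k[z]$ be the operators (12) for equation (13) with $U+z$ in place of $U$. For $k\ge0$ they are unchanged. For $k<0$, the additional drift has size $O(s_k^{1/2})$ in $L^\infty$ after rescaling. The energy estimate therefore gives

$$\|\mathcal T_k[z]-\mathcal T_k\|\le Cs_k^{1/2}.$$

This is at most $1$ if the deterministic time $s_0$ is small. So Lemma 8 applies to the sequence $\mathcal T_k[z]$.

Let $y$ be the real deterministic sequence from Step 4 of §3.2, and put $g_k=(\mathcal T_k[z]-\mathcal T_k)y_k$. Then $\|g_k\|\le Cs_k^{a+2/5}$ for $k<0$, and $g_k=0$ otherwise. Hence $g\in X_\beta$. The sequence

$$y[z]=y+\mathcal L[z]^{-1}g$$

satisfies $\mathcal L[z]\,y[z]=0$. It differs from $y$ by $O(s_k^{a+1/10})$, so the corresponding solution $w[z]$ still satisfies both parts of (11).

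By Lemma 8(a), $w[z]$ depends only on the past of $z$. It depends continuously on $z$, and so it is adapted. Energy estimates for spatial derivatives on the torus, together with the equation, give (15) with deterministic constants.

*Step 2: an adapted microstructure.* On each $I_k\times\mathbb T^d$, the fields $(D(U+z),Dw[z])$ have a deterministic bound and a deterministic modulus of continuity. So the cells and cutoffs in §4.2 can be chosen deterministically.

In each cell, freeze these fields at the initial time of the cell, and round the value to a fixed finite net of admissible pairs. Choose in advance one perturbation for each point of the net. The resulting $\varphi,\psi,\tau$ are adapted. They satisfy (17)–(19) with $U+z$ and $w[z]$ in place of $U$ and $w$.

Define

$$u=U+W+\varphi-w[z]-\psi,\qquad\tilde v=u+2(w[z]+\psi),\qquad f=\mathcal N(u)-\partial_tW.$$

By §4.3, the energy norms of $u$ and $\tilde v$, and the norm of $f$ in $L^{p'}(V_p')$, are bounded by polynomials in $\|W\|_{C([0,T];C^1)}$. Thus $u$ is a $W$-adapted solution, and $u$ and $f$ have the required moments. On $(0,\mathfrak t)$ we have $W=z$, so (21) holds there with $f+\partial_tW$ in place of $f$.

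*Step 3: the second solution.* Define adapted fields $v_n$ as in §4.4, with the noise added. Test their equation with $v_n-W$. The convective term is bounded by $\|\nabla W\|_\infty\|v_n\|_2^2$. Gronwall's inequality then bounds the energy norms of $v_n$ by

$$C\exp\big(C\|W\|_{C([0,T];C^1)}\big),$$

uniformly in $n$. This bound has all moments, by Fernique's theorem. The noise cancels in $v_n-\tilde v$, so (22) holds pathwise for $t\le\mathfrak t$.

By the equation, the sequence $v_n$ is almost surely relatively compact in $\mathcal X=C([0,T];H^{-j})$, and its laws are tight. By (F3), every pathwise limit point solves the equation. It also obeys the energy bound above and (23).

By Prohorov's theorem for Young measures [CRV], there are a subsequence and a probability kernel $Q(\omega,dv)$ on $\mathcal X$ such that

$$\mathbb E\,h(\omega,v_n(\omega))\to\mathbb E\int h(\omega,v)\,Q(\omega,dv)$$

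for all bounded measurable $h$ that are continuous in $v$. Take

$$h(\omega,v)=1\wedge\operatorname{dist}\big(v,\{v_n(\omega):n\ge m\}\big),\qquad m=1,2,\dots$$

This shows that $Q(\omega,\cdot)$ is carried by the limit points of $v_n(\omega)$.

Let $v$ be the second coordinate on the extended space with measure $\mathbb P(d\omega)Q(\omega,dv)$. For each $n$, the increments of $W$ after time $t$ are independent of $(W,v_n)|_{[0,t]}$. This independence passes to the limit. Hence $W$ is a Brownian motion for the filtration generated by $(W,v)$, and $v$ is an adapted solution.

By (16) and (23), $u$ and $v$ almost surely differ on every interval $(0,t)$. Since $u$ is a measurable function of $W$, the laws of $(W,u)$ and $(W,v)$ are different. ∎

## References

- **[ABC]** D. Albritton, E. Brué, M. Colombo, *Non-uniqueness of Leray solutions of the forced Navier–Stokes equations*, Ann. of Math. 196 (2022), 415–455.
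- **[BDS]** D. Breit, L. Diening, S. Schwarzacher, *Solenoidal Lipschitz truncation for parabolic PDEs*, arXiv:1209.6522.
- **[BKP]** M. Bulíček, P. Kaplický, D. Pražák, *Time regularity of flows of non-Newtonian fluids with critical power-law growth*, arXiv:1802.10053.
- **[BMS]** J. Burczak, S. Modena, L. Székelyhidi, *Non uniqueness of power-law flows*, arXiv:2007.08011.
- **[CIJP]** M. Cadiot, A. Ionescu, H. Jia, S. Palasek, *On the non-uniqueness of solutions of the axi-symmetric swirl-free Navier–Stokes equations, II*, arXiv:2611.27984.
- **[CRV]** C. Castaing, P. Raynaud de Fitte, M. Valadier, *Young Measures on Topological Spaces*, Kluwer, 2004.
- **[DM]** M. Dolce, G. Mescolini, *Self-similar instability and forced nonuniqueness: an application to the 2D Euler equations*, arXiv:2411.18452.
- **[DRW]** L. Diening, M. Růžička, J. Wolf, *Existence of weak solutions for unsteady motions of generalized Newtonian fluids*, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 9 (2010), 1–46.
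- **[HQSZ]** T. Y. Hou, X. Qin, P. Song, W. Zhang, *A viscous cascade construction of nonunique Leray–Hopf solutions to the unforced 3D Navier–Stokes equations*, arXiv:2611.06117.
- **[HWY]** T. Y. Hou, Y. Wang, C. Yang, *Nonuniqueness of Leray–Hopf solutions to the unforced incompressible 3D Navier–Stokes equation*, preprint, 2025.
- **[La]** O. A. Ladyzhenskaya, *The Mathematical Theory of Viscous Incompressible Flow*, 2nd ed., Gordon and Breach, 1969.
- **[Li]** J.-L. Lions, *Quelques méthodes de résolution des problèmes aux limites non linéaires*, Dunod, 1969.
- **[LZ]** H. Lü, X. Zhu, *Global-in-time probabilistically strong solutions to stochastic power-law equations: existence and non-uniqueness*, arXiv:2209.02531.
- **[MNRR]** J. Málek, J. Nečas, M. Rokyta, M. Růžička, *Weak and Measure-valued Solutions to Evolutionary PDEs*, Chapman & Hall, 1996.
- **[MS]** S. Müller, V. Šverák, *Convex integration for Lipschitz mappings and counterexamples to regularity*, Ann. of Math. 157 (2003), 715–742.
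- **[TY]** Y. Terasawa, N. Yoshida, *Stochastic power law fluids: existence and uniqueness of weak solutions*, Ann. Appl. Probab. 21 (2011), 1827–1859.
- **[V]** M. Vishik, *Instability and non-uniqueness in the Cauchy problem for the Euler equations of an ideal incompressible fluid*, Parts I and II, preprints, 2018.
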